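\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in,a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Linear bounds for isogenies of prime power degree via Eisenstein congruences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{AMS subject classification: 11G05, 11G18, 11F33, 11F67.}
\thanks{Keywords: cyclic isogenies, modular curves, Eisenstein congruences, Heegner points, gonality.}

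\begin{abstract}
Let $p\le 13$ be a prime and $E$ an elliptic curve without complex multiplication over a number field of degree $d$. We show that a rational cyclic isogeny of $E$ of degree $p^n$ satisfies $p^n<2880\,p^3\,d\,d_p$, where $d_p$ is the $p$-part of $d$, and that $p^n<2880\,p^2d$ when $d$ is odd. No condition is imposed on the ramification of the field, or on the height or reduction of $E$. The bounds are optimal up to the constant for every $d$ which is odd or prime to $p$. As an application, we bound from below the degrees of the non-CM points of $X_0^+(p^n)$.
\end{abstract}
\maketitle

\section*{Introduction}

Let $p$ be a prime and $E$ an elliptic curve without complex multiplication (CM) over a number field of degree $d$. A basic problem on modular curves is to determine how large the degree $p^n$ of a rational cyclic isogeny of $E$ can be, in terms of $d$. By the Riemann--Roch theorem, every $p^n\le 4d$ occurs. In this article we study the question of whether, conversely, $p^n\ll_p d$. Equivalently, one asks whether the non-CM points of $X_0(p^n)$ have degree at least a fixed fraction of the gonality.

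Manin \cite{Manin} bounded $n$ over a fixed number field. A bound depending only on $p$ and $d$ follows from the uniform open image theorem of Cadoret--Tamagawa \cite{CT} (see also Frey \cite{Frey}). It rests on the theorem of Faltings and is not effective. The effective bounds which come from isogeny estimates \cite{GR}, \cite{Lombardo} involve the height of $E$. For torsion points, the work of Merel \cite{Merel} and Parent \cite{Parent} gives a bound exponential in $d$. Polynomial bounds and results on isolated points are known for restricted sets of $j$-invariants, by Clark--Pollack \cite{CP}, Bourdon--Genao \cite{BG}, Bourdon--Ejder \cite{BE} and Calger \cite{Calger}. We know of no published effective bound for isogenies which depends on $p$ and $d$ alone.

Write $d_p$ for the largest power of $p$ dividing $d$. We say that a number field $F$ has a \emph{quadratic step} if it has subfields $F_2\subset F_1\subset F$ with $[F_1:F_2]=2$. A field of odd degree has no quadratic step, and neither has a field of degree $d>2$ with no proper subfield other than $\Q$. Let $w$ be the Atkin--Lehner involution of $X_0(p^n)$. Our argument uses the prime $p$ only through the following property.
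\begin{enumerate}
\item[(rk-$0$)] For every $n\ge2$ and every newform $g\in S_2(\Gamma_0(p^n))$ with $g|w=-g$, we have $L(g,1)\neq0$.
\end{enumerate}
Theorem~\ref{intro main} is our main result, and Theorem~\ref{intro analytic} is its analytic input.

\begin{theorem}[Theorem~\ref{main}]\label{intro main}
Let $p\le13$. Let $E$ be a non-CM elliptic curve over a number field $F$ of degree $d$, with an $F$-rational cyclic isogeny of degree $p^n$. Then
\begin{equation}\label{intro bound}
p^n<2880\,p^3\,d\,d_p .
\end{equation}
If $F$ has no quadratic step, then $p^n<2880\,p^2d$.
\end{theorem}

\begin{theorem}[Theorem~\ref{analytic}]\label{intro analytic}
Every prime $p\le13$ satisfies \textup{(rk-$0$)}.
\end{theorem}

\begin{corollary}[Corollary~\ref{cor}]\label{intro cor}
Let $3\le p\le13$. A non-cuspidal non-CM point of $X_0^+(p^n)=X_0(p^n)/w$ whose degree $d$ is prime to $p$ satisfies $d>p^{n-3}/5760$.
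\end{corollary}

The rational points of these curves were studied by Bilu--Parent--Rebolledo \cite{BPR}. Corollary~\ref{intro cor} reaches degrees which are a fixed fraction of the level.

\begin{remark}
For $p\le 13$, Theorem~\ref{intro main} and Example~\ref{sharp} show that the largest possible $p^n$ has exact order of magnitude $d$ whenever $d$ is odd or $d_p$ is bounded. We do not settle the question in full.
\begin{enumerate}
\item[(i)] If $d$ is even and highly divisible by $p$, then \eqref{intro bound} may be only quadratic in $d$. Removing the factor $d_p$ would give a linear bound for normalizers of non-split Cartan subgroups (Example~\ref{nonsplit}), which our method does not reach.
\item[(ii)] For any given $p$, the property (rk-$0$) follows from a finite list of non-vanishing statements modulo $p$. We verify this list only for $p\le13$, and we do not claim that (rk-$0$) holds for all $p$.
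\end{enumerate}
\end{remark}

The proof has an analytic part and a geometric part. In the analytic part, we express the $p$-adic logarithm of a Heegner point as a CM value of a $p$-adic modular form of level one, as in Bertolini--Darmon--Prasanna \cite{BDP} and Liu--Zhang--Zhang \cite{LZZ}. For $p\le7$ this form is congruent to an Eisenstein series, whatever the level $p^n$. For $p=11,13$ it may also be congruent to a derivative of $\Delta$. A single computation modulo $p$ therefore shows that Heegner points are non-torsion throughout the tower. The use of Eisenstein congruences to detect Heegner points goes back to Mazur \cite{Mazur79}, and the version with $p$-adic logarithms is due to Kriz \cite{Kriz} and Kriz--Li \cite{KrizLi}. Congruences modulo $2$ have also been applied to central values of level one forms of all weights in the recent preprints \cite{Pre1}, \cite{Pre2}.

In the geometric part, we attach to a point of small degree a rational divisor whose class lies, up to a multiple, in an abelian variety of rank zero. Such factors of $J_0(N)$ are the basic tool of \cite{Mazur78} and \cite{Merel}. We kill the torsion by a Hecke operator and compare with the gonality, as in \cite{DKSS}, and find that the divisor itself is zero. This says that a Galois automorphism reverses part of the chain of isogenies. The Galois group fixes a point of the isogeny tree, an observation used by Elkies \cite{Elkies}, so all the reversed parts have the same midpoint. The bound \eqref{intro bound} comes from this last constraint.

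The article is organized as follows. In \S\ref{sec prelim} we collect the results that we quote. In \S\ref{sec congruence} we prove Theorem~\ref{intro analytic}. In \S\ref{sec chains} we study the divisors attached to chains of isogenies, and in \S\ref{sec bound} we prove Theorem~\ref{intro main} and Corollary~\ref{intro cor}. The examples are in \S\ref{sec examples}.

\section{Preliminaries and Setup}\label{sec prelim}

We fix embeddings of $\bar\Q$ into $\C$ and $\bar\Q_p$, and put $G_\Q=\mathrm{Gal}(\bar\Q/\Q)$. A \emph{non-CM point} of a modular curve means a non-cuspidal $\bar\Q$-point whose elliptic curve has no CM.

\subsection{Modular Jacobians}
Let $N=p^n$, let $g\in S_2(\Gamma_0(N))$ be a newform, and let $A_g$ be the corresponding factor of $J_0(N)$. Let $K$ be an imaginary quadratic field of odd discriminant $\delta$ and class number one, in which $p=\mathfrak p\bar{\mathfrak p}$ splits. Here $\mathfrak p$ is the prime given by our embedding. Let $\chi_\delta$ be the character of $K$ and $j_\delta=j(\C/\mathcal O_K)$. The Heegner point is
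\[
x_\delta=(\C/\mathcal O_K,\ \mathfrak p^{-n}/\mathcal O_K)\in X_0(N)(K).
\]

\begin{theorem}[Gross--Zagier {\cite[Theorem I.6.3]{GZ}}]\label{GZ}
If the $g$-component of $[x_\delta-\infty]$ in $J_0(N)(K)\otimes\bar\Q$ is non-zero, then $L(g,s)L(g\otimes\chi_\delta,s)$ has a simple zero at $s=1$.
\end{theorem}

\begin{theorem}[Kolyvagin--Logachev \cite{KL}; see also {\cite[Corollary 14.3]{Kato}}]\label{KL}
If $L(g,1)\ne0$, then $A_g(\Q)$ is finite.
\end{theorem}

For a divisor $D=\sum n_x[x]$ on $X_0(N)_{\bar\Q}$, put $\|D\|=\sum|n_x|$.

\begin{lemma}\label{gonality}
Let $D\neq0$ be a $\Q$-rational divisor of degree zero on $X_0(N)$, supported on non-CM points. If the class of $D$ is torsion, then $\|D\|>N/360$.
\end{lemma}

\begin{proof}
Put $(\ell,c)=(3,1)$ if $p=2$, and $(\ell,c)=(2,2)$ otherwise. By the Eichler--Shimura relation, $T_\ell-\ell-1$ kills $J_0(N)(\F_\ell)$. The torsion in the kernel of the reduction map $J_0(N)(\Q_\ell)\to J_0(N)(\F_\ell)$ is killed by $c$. Hence
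\[
D'=c\,(T_\ell-\ell-1)D
\]
is the divisor of a function defined over $\Q$. In both cases $\|D'\|\le12\|D\|$.

We claim that $D'\ne0$. The correspondence $T_\ell$ makes the non-CM points into an $(\ell+1)$-regular graph with infinite components. If $D'=0$, then each $n_x$ is the average of the multiplicities at the neighbours of $x$. Starting from a point where $|n_x|$ is maximal, we find that $|n_x|$ is constant and non-zero on a whole component. This is impossible, as $D$ has finite support.

Thus $X_0(N)$ has a non-constant function over $\Q$ of degree at most $6\|D\|$. The gonality does not increase under good reduction, so the same holds over $\F_\ell$. This gives
\[
\#X_0(N)(\F_{\ell^2})\le 6\|D\|(\ell^2+1).
\]
On the other hand, Ogg's count of supersingular points \cite{Ogg} gives $\#X_0(N)(\F_{\ell^2})>(\ell-1)N/12$. Since $12(\ell^2+1)/(\ell-1)=60$ for $\ell=2,3$, the lemma follows.
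\end{proof}

\subsection{\texorpdfstring{$p$}{p}-adic and mod \texorpdfstring{$p$}{p} modular forms}
Let $\mathcal O$ be the ring of integers of a finite extension of $\Q_p$, and let $\theta=q\,d/dq$. Let $\mathfrak X$ be the ordinary locus, including the cusp, in the $p$-adic completion of $X(1)_{\Z_p}$. Division by the canonical subgroup of order $p$ defines a finite flat map $\varphi:\mathfrak X\to\mathfrak X$ of degree $p$ which lifts Frobenius.

\begin{theorem}[Serre, Katz]\label{padic}
Let $g=\sum a_mq^m\in S_2(\Gamma_0(p^n))$ have coefficients in $\mathcal O$. Then
\[
F_g=\sum_{p\nmid m}\frac{a_m}{m}\,q^m
\]
is a $p$-adic modular form of level one and weight zero, that is, the $q$-expansion of a function on $\mathfrak X_{\mathcal O}$. Its reduction $\bar F_g$ is a mod $p$ modular form of level one and weight divisible by $p-1$. The trace of $F_g$ under $\varphi$ is zero.
\end{theorem}

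See \cite[Th\'eor\`eme 5.4]{Serre76}, \cite[Th\'eor\`eme 5]{Serre73} and \cite[\S\S3.11, 4.5]{Katz}. The last assertion holds because the trace sends $\sum b_mq^m$ to $p\sum b_{pm}q^m$.

\begin{theorem}[Serre, Tate; {\cite{Serre75}, \cite[Theorem 3.4]{Edixhoven}}]\label{systems}
Let $(b_\ell)_{\ell\ne p}$ be the Hecke eigenvalues of a mod $p$ eigenform of level one and weight divisible by $p-1$.
\begin{enumerate}
\item[(i)] If $p\le3$, then $b_\ell=1+\ell$.
\item[(ii)] If $p\ge5$, then $b_\ell=\ell^ic_\ell$, where $(c_\ell)$ are the eigenvalues of a mod $p$ eigenform of level one and weight $k\le p+1$, and $k+2i\equiv0\pmod{p-1}$.
\end{enumerate}
\end{theorem}

The congruence in (ii) comes from comparing the determinants of the associated Galois representations.

Let $E_k$ be the Eisenstein series of weight $k$ with constant term $1$. Put $P=E_2$, $Q=E_4$, $R=E_6$ and $\partial=12\theta$. Ramanujan's identities are
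\begin{equation}\label{ramanujan}
\partial P=P^2-Q,\qquad \partial Q=4(PQ-R),\qquad \partial R=6(PR-Q^2),\qquad \partial\Delta=12P\Delta .
\end{equation}
For $p\ge5$, the $q$-expansions of mod $p$ forms of level one make up the algebra $\F_p[Q,R]/(E_{p-1}-1)$, in which $P=E_{p+1}$ (see \cite[\S1]{Serre73}).

\section{Congruences for the logarithm of a Heegner point}\label{sec congruence}

In this section $g$ is a newform of weight two on $\Gamma_0(p^n)$ with $n\ge2$. Thus $U_pg=0$, and $\theta F_g=g$. Put $\omega_g=g\,dq/q$, and let $\log_g:J_0(p^n)(\bar\Q_p)\to\bar\Q_p$ be the $p$-adic logarithm attached to $\omega_g$.

\subsection{The logarithm on the ordinary locus}
Take the model of $X_0(p^n)$ over $\Z_p$, and remove the components of the special fibre which do not contain $\infty$. The resulting scheme $\mathcal U$ is smooth over $\Z_p$. The canonical subgroup of order $p^n$ identifies $\mathfrak X$ with the $p$-adic completion of $\mathcal U$ (see \cite[Chapter 13]{KM}). The Heegner point $x_\delta$ is a point of $\mathfrak X$, because the canonical subgroup of $\C/\mathcal O_K$ is its $\mathfrak p^n$-torsion.

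\begin{lemma}\label{log}
For every $\bar\Q_p$-point $x$ of the generic fibre of $\mathfrak X$, we have $\log_g[x-\infty]=F_g(x)$.
\end{lemma}

\begin{proof}
Put $G(x)=\log_g[x-\infty]$. As $\mathcal U$ is smooth, the map $x\mapsto[x-\infty]$ extends to a morphism from $\mathcal U$ to the N\'eron model of $J_0(p^n)$. It therefore sends each residue disc of $\mathfrak X$ into a coset of the formal group. So on each residue disc $G$ is a convergent power series with $dG=\omega_g$. By comparing $q$-expansions, we also have $dF_g=\omega_g$. Hence $G-F_g$ is constant on each residue disc.

Let $x'=\varphi(x)$, and let $y_1,\dots,y_p$ be the points of $\varphi^{-1}(x')$, counted with multiplicity. Since $\varphi$ lifts Frobenius, they all lie in the residue disc of $x$. As divisors, $U_p(x')=\sum y_i$ and $U_p(\infty)=p\cdot\infty$. Thus $\sum G(y_i)$ is the logarithm of $[x'-\infty]$ with respect to $U_pg$, which is zero. By Theorem~\ref{padic}, $\sum F_g(y_i)=0$ as well. Therefore $p\,(G-F_g)(x)=0$.
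\end{proof}

\subsection{Non-vanishing modulo \texorpdfstring{$p$}{p}}
The form $\bar F_g$ is an eigenform for $T_\ell$, $\ell\neq p$, with eigenvalue $a_\ell/\ell$. Its first coefficient is $1$, and its coefficients at multiples of $p$ vanish. It is therefore determined by its eigenvalues.

\begin{lemma}\label{list}
If $p\le3$, then $\bar F_g=\Delta$. If $5\le p\le13$, then $\bar F_g$ is a non-zero multiple of $\theta^ih$, where $1\le i\le p-1$, the weight $k$ of $h$ satisfies $k+2i\equiv0\pmod{p-1}$, and one of the following holds:
\begin{enumerate}
\item[(i)] $h=E_k$ with $k\in\{2,4,6\}$ and $k\le(p+1)/2$;
\item[(ii)] $h=\Delta$ and $p\in\{11,13\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $p\le3$ this follows from Theorem~\ref{systems}(i), since $\tau(2)=-24$ and $\tau(3)=252$ are divisible by $2$ and $3$ respectively.

Let $5\le p\le13$, and apply Theorem~\ref{systems}(ii). In weight at most $14$, the only normalized cusp form is $\Delta$, which gives case (ii). Every other system of eigenvalues is Eisenstein. For these, $b_\ell=\ell^a+\ell^b$ with $a+b\equiv-1\pmod{p-1}$. Then $b-a$ is odd. After exchanging $a$ and $b$ if necessary, we have $b-a\equiv k-1\pmod{p-1}$ with $k$ even and $2\le k\le(p+1)/2$. Choose $i\equiv a\pmod{p-1}$ in $[1,p-1]$. Then
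\[
\bar F_g=\sum_{m\ge1}m^i\sigma_{k-1}(m)q^m .
\]
The series $\theta^iE_k$ is this sum multiplied by $-24$, $240$ or $-504$, for $k=2,4,6$ respectively. The multiplier is prime to $p$ in the stated range of $k$.
\end{proof}

\begin{proposition}\label{cm}
Let $p\le13$. There is $\delta\in\{-3,-7,-11,-19,-43\}$ such that $p$ splits in $\Q(\sqrt\delta)$ and $F_g(x_\delta)$ is a $p$-adic unit.
\end{proposition}

\begin{proof}
We must find $\delta$ such that $\bar F_g$ does not vanish at $j_\delta$ modulo $p$. The five values of $j_\delta$ are $0$, $-15^3$, $-32^3$, $-96^3$ and $-960^3$.

If $p\le3$, then $Q\equiv1$ and so $\bar F_g=\Delta/Q^3=1/j$. We take $\delta=-7$ for $p=2$ and $\delta=-11$ for $p=3$.

Let $p\ge5$. Choose $Q_0,R_0\in\F_p$ with $1728Q_0^3/(Q_0^3-R_0^2)=j_\delta$, and let $P_0$ be the value of $E_{p+1}/E_{p-1}$ at $(Q_0,R_0)$. It is computed from
\[
E_8=Q^2,\qquad E_{10}=QR,\qquad 691E_{12}=441Q^3+250R^2,\qquad E_{14}=Q^2R .
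\]
Let $h$ and $i$ be as in Lemma~\ref{list}. By \eqref{ramanujan}, $\partial^ih$ is a weighted homogeneous polynomial in $P,Q,R$. Hence $\bar F_g$ vanishes at $j_\delta$ if and only if $\partial^ih$ vanishes at $(P_0,Q_0,R_0)$.

We evaluate these derivatives by a recursion, in the manner of \cite{VZ}. Solve
\[
P'=P^2-Q,\qquad Q'=4(PQ-R),\qquad R'=6(PR-Q^2),\qquad S'=12PS
\]
in power series in $t$ over $\F_p$, up to degree $p-1$, with initial values $(P_0,Q_0,R_0,1)$. For $h=P,Q,R$, the coefficient of $t^i$ in $h(t)$ is $(\partial^ih)(P_0,Q_0,R_0)/i!$. The coefficient of $t^i$ in $S(t)$ is the corresponding quantity for $h=\Delta$, divided by the non-zero value of $\Delta$. The table lists the coefficients of $t^0,t^1,t^2,\dots$. Those allowed by Lemma~\ref{list} are in bold.
\[
\renewcommand{\arraystretch}{1.1}
\begin{array}{|c|c|c|l|}
\hline
p&\delta&&\text{coefficients modulo }p\\
\hline
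5&-19&P&4,\ \mathbf2,\ 3,\ \mathbf1\\
&&Q&4,\ 0,\ 0\\
&&R&1,\ 3,\ 2\\
\hline
7&-19&P&3,\ 5,\ \mathbf4,\ 1,\ 4,\ \mathbf6\\
&&Q&4,\ \mathbf1,\ 4,\ 2,\ \mathbf6\\
&&R&3,\ 0,\ 0,\ 0\\
\hline
11&-7&P&3,\ 3,\ 1,\ 7,\ \mathbf2,\ 1,\ 10,\ 5,\ 8,\ \mathbf7\\
&&Q&6,\ 5,\ 5,\ \mathbf7,\ 6,\ 5,\ 7,\ 1,\ \mathbf9\\
&&R&3,\ 3,\ \mathbf6,\ 0,\ 5,\ 9,\ 2,\ \mathbf9\\
&&S&1,\ 3,\ 6,\ 2,\ \mathbf3,\ 0,\ 10,\ 4,\ 8,\ \mathbf3\\
\hline
13&-43&P&1,\ 9,\ 6,\ 2,\ 2,\ \mathbf{12},\ 12,\ 2,\ 2,\ 12,\ 6,\ \mathbf8\\
&&Q&5,\ 6,\ 9,\ 0,\ \mathbf3,\ 12,\ 7,\ 5,\ 11,\ 3,\ \mathbf0\\
&&R&10,\ 1,\ 2,\ \mathbf7,\ 12,\ 8,\ 11,\ 2,\ 1,\ \mathbf{10}\\
&&S&1,\ 12,\ 9,\ 11,\ 4,\ 5,\ \mathbf{10},\ 9,\ 2,\ 6,\ 10,\ 11,\ \mathbf{11}\\
\hline
\end{array}
\]
The only bold entry which vanishes has $p=13$, $h=Q$ and $i=10$. In this case we take $\delta=-3$ instead, with $(P_0,Q_0,R_0)=(0,0,1)$. Then
\[
Q(t)=-4t+20t^4-\tfrac{192}{7}t^7+\tfrac{256}{7}t^{10}+\cdots,
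\]
and the coefficient of $t^{10}$ is non-zero modulo $13$. In every case $p$ splits in the chosen field.
\end{proof}

\begin{theorem}\label{analytic}
Let $p\le13$ and $n\ge2$. Every newform $g\in S_2(\Gamma_0(p^n))$ satisfies $\mathrm{ord}_{s=1}L(g,s)\le1$. In particular, \textup{(rk-$0$)} holds.
\end{theorem}

\begin{proof}
Take $\delta$ as in Proposition~\ref{cm}. By Lemma~\ref{log}, $\log_g[x_\delta-\infty]\ne0$. As $\log_g$ factors through the $g$-component, Theorem~\ref{GZ} gives the first assertion. If $g|w=-g$, then the sign of the functional equation is $+1$. The order of vanishing is then even, and hence zero.
\end{proof}

\section{Chains of isogenies and their divisors}\label{sec chains}

In this section $p$ is any prime.

\subsection{Chains}
Consider the graph whose vertices are the non-CM $j$-invariants in $\bar\Q$, with an edge between two vertices if the curves are related by an isogeny of degree $p$. A cyclic isogeny between two given non-CM curves is unique up to sign. So the graph is a disjoint union of $(p+1)$-regular trees, and $G_\Q$ acts on it.

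A \emph{chain} of length $n$ is a path $\gamma=(j_0,\dots,j_n)$ without backtracking. Its vertices are distinct. The chains of length $n$ are in $G_\Q$-equivariant bijection with the non-CM points of $X_0(p^n)$, and $w$ reverses a chain. Put
\[
\Q(\gamma)=\Q(j_0,\dots,j_n),\qquad \deg\gamma=[\Q(\gamma):\Q],\qquad r(\gamma)=p^{-n}\deg\gamma .
\]
The degree of a subchain divides $\deg\gamma$. If $n\ge2$ and $\gamma'$ is obtained by deleting one end vertex, then $\gamma'$ has exactly $p$ extensions at that end. Hence $\deg\gamma'\le\deg\gamma\le p\deg\gamma'$, that is,
\begin{equation}\label{monotone}
r(\gamma')/p\le r(\gamma)\le r(\gamma').
\end{equation}
Equality holds on the right exactly when these $p$ extensions are all Galois conjugate.

\begin{definition}
A chain $\gamma$ is \emph{small} if $r(\gamma)\le1/(2880p^2)$. A chain of length at least $2$ is \emph{reduced} if deleting either end vertex strictly increases $r$.
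\end{definition}

A small chain has length at least $3$. A chain which contains a small chain is small, by \eqref{monotone}.

\subsection{Projection to the new part}
Let $n\ge3$. Let $\pi_1,\pi_2:X_0(p^n)\to X_0(p^{n-1})$ be the degeneracy maps which delete the first and the last vertex, and put $e_i=\pi_i^*\pi_{i*}$. The \emph{middle} of a chain $(j_0,\dots,j_n)$ is the chain $\beta=(j_1,\dots,j_{n-1})$.

The chains with a given middle $\beta$ are indexed by a product $V_1\times V_2$, where $V_1$ and $V_2$ are the sets of $p$ possible first and last vertices. On divisors supported on these chains, $e_i$ is summation over $V_i$. It follows that the correspondences $e_1$ and $e_2$ commute, that $e_i^2=pe_i$, and that $we_1=e_2w$. Put
\[
\nu=(p-e_1)(p-e_2).
\]
Then $\nu^2=p^2\nu$ and $\nu w=w\nu$. For a divisor $Z$ supported on non-CM points, $\nu Z$ has degree zero and
\begin{equation}\label{norm}
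\|\nu Z\|\le4(p-1)^2\|Z\| .
\end{equation}
We write $Z_\gamma$ for the sum of the distinct Galois conjugates of a chain $\gamma$.

\begin{lemma}\label{nonzero}
Let $\gamma$ be a reduced chain of length $n\ge3$ with middle $\beta$. Then $\nu Z_\gamma\neq0$, and the middle of every chain in its support is Galois conjugate to $\beta$.
\end{lemma}

\begin{proof}
The second assertion holds because $\nu$ does not change middles. For the first, let $\Omega\subset V_1\times V_2$ be the set of conjugates of $\gamma$ with middle $\beta$. If $\nu Z_\gamma=0$, then the indicator function of $\Omega$ is killed by $\nu$. It is therefore of the form $u_1(v_1)+u_2(v_2)$, with $u_i:V_i\to\Q$.

If both $u_1$ and $u_2$ were non-constant, this sum would take at least three values. So one of them, say $u_2$, is constant. Then $\{j_0\}\times V_2\subset\Omega$, so the $p$ extensions of $(j_0,\dots,j_{n-1})$ are conjugate. This contradicts the assumption that $\gamma$ is reduced.
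\end{proof}

\begin{proposition}\label{reversal}
Assume \textup{(rk-$0$)}. Let $\gamma$ be a small reduced chain with middle $\beta$. Then some $\sigma\in G_\Q$ sends $\beta$ to its reverse.
\end{proposition}

\begin{proof}
Let $n\geq 3$ be the length of $\gamma$, and put $D=(1-w)\nu Z_\gamma$. We first show that the class of $D$ is torsion.

On $S_2(\Gamma_0(p^n))$, the operator $e_i/p$ is the orthogonal projection onto $\pi_i^*S_2(\Gamma_0(p^{n-1}))$. These two subspaces span the old subspace, and the two projections commute. So $\nu/p^2$ is the projection onto the new subspace. Hence the abelian variety
\[
B=(1-w)\nu J_0(p^n)
\]
is isogenous over $\Q$ to a product of factors $A_g$, where $g$ is a newform of level $p^n$ with $g|w=-g$. By (rk-$0$) and Theorem~\ref{KL}, the group $B(\Q)$ is finite. Now $\nu Z_\gamma$ is a rational divisor of degree zero, and $p^2D=(1-w)\nu(\nu Z_\gamma)$. So the class of $p^2D$ lies in $B(\Q)$, as required.

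By \eqref{norm} and the smallness of $\gamma$,
\[
\|D\|\le8p^2\deg\gamma\le p^n/360 .
\]
Lemma~\ref{gonality} now forces $D=0$. Thus $\nu Z_\gamma$ is invariant under reversal. By Lemma~\ref{nonzero}, its support contains a chain, and the middles of this chain and of its reverse are both conjugate to $\beta$. Since reversal commutes with $G_\Q$, the reverse of $\beta$ is conjugate to $\beta$.
\end{proof}

\section{The bound for cyclic isogenies}\label{sec bound}

Let $p$ be a prime satisfying (rk-$0$), and fix a small chain $\gamma$. Let $\mathcal T$ be the tree containing $\gamma$, viewed as a metric tree, and let $\Gamma\subset G_\Q$ be its stabilizer. The orbit of a vertex under $\Gamma$ is finite. So $\Gamma$ fixes the centre $o$ of the finite subtree spanned by such an orbit, which is a vertex or the midpoint of an edge. Let $z$ be the point of the segment $\gamma$ nearest to $o$. We call a subchain of $\gamma$ \emph{centred} if its midpoint is $z$.

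\begin{lemma}\label{centred}
Let $\gamma'$ be a small subchain of $\gamma$. Then $\gamma'$ contains a centred, small, reduced chain. The longest centred subchain $\gamma''$ of $\gamma'$ satisfies $r(\gamma'')=r(\gamma')$.
\end{lemma}

\begin{proof}
Delete end vertices from $\gamma'$, one at a time, for as long as this can be done without changing $r$. The chains obtained are small, so they have length at least $3$. The process stops at a small reduced chain $\alpha$ with $r(\alpha)=r(\gamma')$.

By Proposition~\ref{reversal}, some $\sigma\in G_\Q$ reverses the middle $\beta$ of $\alpha$. Then $\sigma\in\Gamma$, so $\sigma$ fixes $o$. It therefore fixes the point of $\beta$ nearest to $o$, which must be the midpoint of $\beta$. As $\beta$ has positive length, this midpoint is not an end of $\beta$. In a tree, the point of $\beta$ nearest to $o$ is $z$ if $z\in\beta$, and is an end of $\beta$ otherwise. Hence the midpoint of $\beta$ is $z$, and $\alpha$ is centred.

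Finally, $\alpha\subset\gamma''\subset\gamma'$, and \eqref{monotone} gives $r(\alpha)\ge r(\gamma'')\ge r(\gamma')$. So all three values are equal.
\end{proof}

\begin{proposition}\label{structure}
Let $\gamma$ be a small chain of length $n$.
\begin{enumerate}
\item[(i)] The field $\Q(\gamma)$ has a quadratic step.
\item[(ii)] There is $s\ge0$ such that $p^s$ divides $\deg\gamma$ and $p^n<2880\,p^{s+3}\deg\gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) By Lemma~\ref{centred} and Proposition~\ref{reversal}, some $\sigma\in G_\Q$ reverses a subchain $\beta$ of positive length. The two ends of $\beta$ are distinct. So $\sigma$ restricts to an automorphism of $\Q(\beta)$ of order two.

(ii) Let $\gamma_0\subset\gamma_1\subset\dots\subset\gamma_m$ be all the centred subchains of $\gamma$. Thus $\gamma_0$ has length $0$ or $1$, and $\gamma_k$ extends $\gamma_{k-1}$ by one vertex at each end. By Lemma~\ref{centred}, $r(\gamma_m)=r(\gamma)$. Let $k_0$ be the least index such that $\gamma_{k_0}$ is small. Then $k_0\ge1$, and we put $s=m-k_0$.

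For $1\le k\le m$, let $\gamma_k'$ be $\gamma_k$ with its last vertex deleted. Its longest centred subchain is $\gamma_{k-1}$. So by Lemma~\ref{centred},
\begin{equation}\label{step}
\gamma_k'\text{ small}\quad\Longrightarrow\quad r(\gamma_k')=r(\gamma_{k-1}),\quad\text{that is,}\quad \deg\gamma_k'=p\deg\gamma_{k-1}.
\end{equation}
Since $\gamma_{k_0-1}$ is not small, \eqref{step} shows that $\gamma_{k_0}'$ is not small. Hence, by \eqref{monotone},
\[
r(\gamma_{k_0})\ge r(\gamma'_{k_0})/p>1/(2880p^3).
\]
For $k>k_0$, the chain $\gamma_k'$ contains $\gamma_{k_0}$, and so it is small. By \eqref{step}, $p\deg\gamma_{k-1}$ divides $\deg\gamma_k$. In particular $r(\gamma_k)\ge r(\gamma_{k-1})/p$. Applying this for the $s$ values $k=k_0+1,\dots,m$, we find that $p^s$ divides $\deg\gamma_m$, and hence $\deg\gamma$, and that
\[
r(\gamma)=r(\gamma_m)>1/(2880p^{s+3}). \qedhere
\]
\end{proof}

\begin{theorem}\label{main}
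Let $p$ be a prime satisfying \textup{(rk-$0$)}, for instance any $p\le13$. Let $F$ be a number field of degree $d$ such that $X_0(p^n)(F)$ contains a non-CM point. Then $p^n<2880\,p^3\,d\,d_p$. If $F$ has no quadratic step, then $p^n<2880\,p^2d$.
\end{theorem}

\begin{proof}
Let $\gamma$ be the chain of the given point. Then $\Q(\gamma)\subset F$, so $\deg\gamma$ divides $d$. If $\gamma$ is not small, then $p^n<2880p^2d$, and both assertions hold. If $\gamma$ is small, then $F$ has a quadratic step by Proposition~\ref{structure}(i). In that case the first assertion follows from Proposition~\ref{structure}(ii), because $p^s\le d_p$. The primes $p\le13$ satisfy (rk-$0$) by Theorem~\ref{analytic}.
\end{proof}

An $F$-rational cyclic isogeny of degree $p^n$ of a non-CM curve gives a non-CM point of $X_0(p^n)(F)$. So Theorem~\ref{intro main} follows.

\begin{corollary}\label{cor}
Let $3\le p\le13$, and let $F$ be a number field of degree $d$.
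\begin{enumerate}
\item[(i)] If $X_0^+(p^n)(F)$ contains a non-CM point, then $p^n<5760\,p^3\,d\,d_p$.
\item[(ii)] If $E/F$ has no CM, and the Galois action on $E[p^m]$ is by diagonal and antidiagonal matrices in some basis, then $p^{2m}<5760\,p^3\,d\,d_p$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (i), the point lifts to $X_0(p^n)$ over a field of degree $d$ or $2d$. In (ii), the cyclic subgroups $C_1,C_2$ generated by the basis vectors are rational over a field of degree $d$ or $2d$. The composite $E/C_1\to E\to E/C_2$, where the first map is dual to the quotient map, is cyclic of degree $p^{2m}$. In both cases we apply Theorem~\ref{main}, noting that $(2d)_p=d_p$.
\end{proof}

\section{Examples}\label{sec examples}

The first example shows that a linear bound cannot be improved in any degree. The second explains the factor $d_p$.

\begin{example}\label{sharp}
Let $p^n\le4d$. The genus of $X_0(p^n)$ is at most $p^{n-1}(p+1)/12\le p^n/8$, so $d$ is at least twice the genus. By Riemann--Roch, there is a function on $X_0(p^n)$, defined over $\Q$, with polar divisor $d\cdot\infty$. By Hilbert's irreducibility theorem, infinitely many of its fibres are closed points of degree exactly $d$. There are only finitely many cusps and CM points of bounded degree. Hence infinitely many non-CM $j$-invariants belong to curves with a rational cyclic $p^n$-isogeny over a field of degree $d$.

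Let $I_p(d)$ be the largest power of $p$ which occurs as the degree of such an isogeny. For $p\le13$ and $d$ odd or prime to $p$, we conclude that
\[
4d/p<I_p(d)<2880\,p^3d .
\]
\end{example}

\begin{example}\label{nonsplit}
Let $p$ be odd. Let $E$ be an elliptic curve over a number field of degree $e$ whose mod $p^m$ Galois image lies in the normalizer of a non-split Cartan subgroup. The projective image has order at most $2(p+1)p^{m-1}$. So all cyclic subgroups of $E[p^m]$ are rational over a field of degree $d\le2e(p+1)p^{m-1}$. As in Corollary~\ref{cor}, a curve isogenous to $E$ then has a cyclic isogeny of degree $p^{2m}$ over this field.

For a CM curve with $p$ inert this happens for every $m$, and gives isogenies whose degree is quadratic in $d$. For non-CM curves, the bound \eqref{intro bound} without the factor $d_p$ would imply $p^m\ll_p e$. Thus a linear bound in all degrees contains a uniform bound for the normalizers of non-split Cartan subgroups, which we do not prove here.
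\end{example}

\end{document}
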